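\documentclass[11pt]{amsart}

\usepackage{amsthm,amsmath,amssymb,amsfonts}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\VV}{{\mathcal V}}
\newcommand{\WW}{{\mathcal W}}
\newcommand{\EE}{{\mathcal E}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fh}{{\mathfrak h}}
\newcommand{\ft}{{\mathfrak t}}
\newcommand{\db}{\bar\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Ext}{Ext}

\allowdisplaybreaks

\begin{document}

\title[Positive holomorphic sectional curvature and Euler characteristic]{On K\"ahler manifolds of positive holomorphic sectional curvature and vanishing Euler characteristic}
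\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A classical theorem of Bishop and Goldberg states that a compact K\"ahler surface of positive holomorphic sectional curvature has positive Euler characteristic. We prove that this holomorphic analog of Hopf's sign conjecture fails in every complex dimension $n\geq 4$. More precisely, over any smooth intersection of two quadrics in $\PP^5$, we construct a holomorphic $\PP^1$-bundle whose total space carries a K\"ahler metric of positive holomorphic sectional curvature. The Euler characteristic of such a fourfold is zero.
\end{abstract}

\maketitle

\section{Introduction and statement of the results}
Hopf's sign conjecture asks whether positive sectional curvature forces a compact manifold of even dimension to have positive Euler characteristic. For K\"ahler manifolds, the same question can be asked about the holomorphic sectional curvature $H$. In 1964, Bishop and Goldberg \cite{BG} answered it affirmatively in complex dimension two by showing that the Gauss-Bonnet integrand is positive. To our knowledge, the question has remained open in all higher dimensions.\par

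The available evidence has been in favor of an affirmative answer. A compact K\"ahler manifold with $H>0$ is simply connected by Tsukamoto \cite{Tsukamoto}, and it has no non-zero holomorphic forms of positive degree by Yang \cite{Yang}, so its holomorphic Euler characteristic is $1$. The projective bundle constructions of Hitchin \cite{Hitchin} and Alvarez-Heier-Zheng \cite{AHZ} preserve the positivity of both $H$ and the topological Euler characteristic. More recently, Zhang \cite{Zhang} obtained metrics with $H>0$ on compact K\"ahler reductions of $\CC^N$ and on iterated point blow-ups of projective toric manifolds. These manifolds have no rational cohomology in odd degree (see \cite{Kirwan} for the reductions). Our first main theorem shows that the answer is nevertheless negative.

\begin{theorem}\label{mthm_euler}
For every $n\geq 4$, there exists a rational projective manifold of complex dimension $n$ which has Euler characteristic zero and carries a K\"ahler metric of positive holomorphic sectional curvature.
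\end{theorem}

\begin{remark}
We do not decide the case $n=3$. Neither do we know whether the Euler characteristic of a compact K\"ahler manifold with $H>0$ can be negative.
\end{remark}

Theorem \ref{mthm_euler} is a consequence of our second main theorem, which identifies the examples.

\begin{theorem}\label{mthm_bundle}
Let $M\subset \PP^5$ be a smooth complete intersection of two quadrics. Then there exists a holomorphic vector bundle $\VV$ of rank two on $M$ such that $\PP(\VV)$ carries a K\"ahler metric of positive holomorphic sectional curvature.
\end{theorem}

The Betti numbers of $\PP(\VV)$ are $1,0,2,4,2,4,2,0,1$. Note that \cite{AHZ} does not apply here, because we do not know whether $M$ itself has a K\"ahler metric with $H>0$.\par

Our starting point is that $M$ is a moduli space of stable bundles on a curve of genus two. By a theorem of Itoh \cite{Itoh}, its natural metric has $H\geq 0$. The zeros of $H$ are the tangent directions of finitely many flat totally geodesic elliptic curves. Since the first variation of $H$ has mean value zero on each of these curves, any gain must come from a term of higher order. We shall see that the curvature of a vector bundle can produce such a term on its projectivization. For the universal bundle, the second order term becomes a square after a correction of the K\"ahler potential, and it is positive except along two sections over each elliptic curve. We remove these remaining zeros by changing the universal bundle near the curves, and we then extend the result from an infinitesimal neighborhood of the curves to all of $M$.

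\begin{remark}
Several of our tools are taken from earlier work. Shrinking the fibers of a projective bundle is the method of \cite{Hitchin} and \cite{AHZ}. The extension of the bundle rests on the Hartshorne-Serre construction \cite{Hartshorne}. The study of higher order variations of curvature along flat tori goes back to Bourguignon-Deschamps-Sentenac \cite{BDS} in the Riemannian setting, and it is also the strategy of Brendle-Hung \cite{BH} on $S^2\times S^2$. The main new ingredients are the identity in Proposition \ref{green} and its use in Subsection \ref{proof_bundle}.
\end{remark}

Section \ref{background} fixes our conventions, reviews the geometry of the moduli space and contains the extension result for vector bundles. The two theorems are proven in Section \ref{proof_section}.

\section{Background material from differential and algebraic geometry}\label{background}
We work over $\CC$. Hermitian products are linear in the first variable, $TM$ is the holomorphic tangent bundle, and $\PP(\VV)$ is the bundle of lines in $\VV$.

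\subsection{Curvature along holomorphic discs}
Let $M$ be a K\"ahler manifold with K\"ahler form $\omega=\sqrt{-1}\sum g_{i\bar j}dz_i\wedge d\bar z_j$. We write $R(v,\bar w)=[\nabla_v,\nabla_{\bar w}]-\nabla_{[v,\bar w]}$ and
$$R(v)=\la R(v,\bar v)v,v\ra,\qquad H(v)=R(v)/|v|^4.$$
Every holomorphic disc $c(t)$ in $M$ satisfies
\begin{equation}\label{disc}
-\partial_t\partial_{\bar t}|c'|^2=R(c')-|\nabla_tc'|^2\leq R(c').
\end{equation}
Thus, to prove $R(v)>0$, it suffices to find one disc with $c'(0)=v$ for which the left-hand side is positive at $t=0$.\par

Let $S$ be the complex vector field on the total space of $TM$ whose value at $v$ is the horizontal lift of $v$. The fields $S$ and $\bar S$ act by covariant differentiation on sections of the pull-back of any bundle with connection on $M$.\par

Let $\fh$ be a real Euclidean vector bundle on $M$ with a metric connection. By a {\it closed hermitian form with values in $\fh$}, we mean a tensor $\chi(v,\bar w)\in\fh\otimes\CC$ with $\chi(v,\bar v)\in\fh$ and $(\nabla_a\chi)(v,\bar w)=(\nabla_v\chi)(a,\bar w)$. For $v\in T_xM$ and $\mu\in\fh_x$, we define $\Lambda\chi(v)\in\fh_x\otimes\CC$ and $B=B(v,\mu)\in T_xM$ by
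\begin{align}
\Lambda\chi(v)&=-\bar SS\big(\chi(v,\bar v)\big)+\chi(R(v,\bar v)v,\bar v),\label{def_Lambda}\\
\la w,B\ra&=\la(\nabla_{\bar v}\chi)(w,\bar v),\mu\ra\qquad (w\in T_xM).\label{def_B}
\end{align}
If $\gamma$ is a holomorphic disc with $\gamma'(0)=v$ and $\nabla_t\gamma'(0)=w$, then $\nabla_{\bar t}\gamma'=0$ and $\nabla_{\bar t}\nabla_t\gamma'(0)=-R(v,\bar v)v$. Hence the product rule gives, at $t=0$,
\begin{equation}\label{variation}
-\la\nabla_{\bar t}\nabla_t(\chi(\gamma',\bar\gamma')),\mu\ra=\la\Lambda\chi(v),\mu\ra-2\re\la w,B\ra-\la\chi(w,\bar w),\mu\ra.
\end{equation}

\subsection{The Narasimhan-Seshadri metric}
Let $C$ be a compact Riemann surface of genus two with an area form. Let $W$ be a smooth hermitian bundle of rank two and degree one on $C$, with a fixed unitary connection on $\det W$. We denote by $\fg$ the bundle of traceless endomorphisms of $W$, with the product $\tr(ab^*)$. Let $\cF$ be the set of unitary connections on $W$ which induce the given connection on $\det W$ and a flat connection on $\fg$. Let $\cG$ be the group of special unitary gauge transformations modulo $\pm1$. We write $\cA^0$ and $\cA^1$ for the spaces of smooth $\fg$-valued functions and $(0,1)$-forms, with their $L^2$ products.\par

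We shall use the following standard facts, see \cite{NS}, \cite{AB} and \cite[Chapter VII]{Kobayashi}. For each $\theta\in\cF$, the operator $\db:\cA^0\to\cA^1$ is injective. In particular, $\fg$ has no non-zero parallel sections. The group $\cG$ acts freely, and $M=\cF/\cG$ is a compact complex threefold, the moduli space of stable bundles with the given determinant. Its tangent space is the space $\ker\db^*\subset\cA^1$ of harmonic forms, where $v$ corresponds to the variation $v-v^*$ of $\theta$. These variations are the horizontal vectors of a connection $D$ on the principal bundle $\cF\to M$. The $L^2$ product on $\ker\db^*$ is the {\it Narasimhan-Seshadri metric}. Finally, by Newstead \cite{Newstead} and Narasimhan-Ramanan \cite{NR}, the threefolds $M$ obtained in this way are exactly the smooth complete intersections of two quadrics in $\PP^5$.\par

The curvature formulae below are known (see \cite{Itoh}, \cite{Kobayashi}, \cite{ZT}). We derive them in order to fix all signs and constants. Put $\Delta=\db^*\db$ and $G=\Delta^{-1}$, and let $P=1-\db G\db^*$ be the harmonic projection. For $v,w\in\cA^1$, let $\ad_v:\cA^0\to\cA^1$ be the map $s\mapsto[v,s]$, and set
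$$m(w,v)=\ad_v^*w,\qquad u(w,v)=Gm(w,v).$$
Take a local coordinate $y$ on $C$ and a local flat trivialization of $\fg$. If $\varpi$ is the density of the area form and $(0,1)$-forms are identified with their coefficients, then
$$\db^*w=-\varpi^{-1}\partial_yw,\qquad m(w,v)=\varpi^{-1}[v^*,w].$$
It follows that $G$ commutes with $s\mapsto s^*$ and that $u(w,v)^*=u(v,w)$. For harmonic $v$, we abbreviate
$$u=u(v,v),\quad N=\ad_v,\quad A=\db^*N,\quad K=N^*N-A^*GA-AGA^*.$$
Then $As=-\varpi^{-1}[v,\partial_ys]$ and $A^*s=\varpi^{-1}[v^*,\partial_{\bar y}s]$. Consequently,
\begin{equation}\label{star}
(A^*s)^*=A(s^*)=m(v,\db s),\qquad N^*PN=N^*N-A^*GA.
\end{equation}\par

We regard $\cA^0$ and $\cA^1$ as bundles on $M$ associated to $\cF$. By the definition of $D$, we have $D_v\db=\ad_v$ and $D_{\bar v}\db=0$. Let $\nabla=PD$ be the induced metric connection on $TM\subset\cA^1$. Differentiating $\db^*w=0$ for a vector field $w$ yields
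\begin{equation}\label{sff}
D_vw=\nabla_vw,\qquad D_{\bar v}w=\nabla_{\bar v}w-\db u(w,v).
\end{equation}
The curvature $F$ of $D$ takes its values in $\cA^0$, and the exterior covariant derivative of $D\db$ is $[\ad_F,\db]=-\ad_{\db F}$. In view of \eqref{sff}, the harmonic part of this equation says that $\nabla$ is torsion free. Thus, the metric is K\"ahler with Levi-Civita connection $\nabla$. The $\db$-exact part says that $F$ has type $(1,1)$ and
\begin{equation}\label{univ_curv}
F(w,\bar v)=-u(w,v).
\end{equation}
The Gauss equation for $TM\subset\cA^1$ now reads
$$\la R(v,\bar v)v,w\ra=\la[-u,v],w\ra+\la\db u,\db u(w,v)\ra=2\la Nu,w\ra,$$
so that
\begin{equation}\label{itoh}
R(v,\bar v)v=2PNu,\qquad R(v)=2\|\db u\|^2\geq0.
\end{equation}\par

For $p\in C$, the fiber $\fg_p$ gives an associated bundle on $M$, which we again call $\fg_p$. Likewise, $\PP(W_p)$ gives a holomorphic $\PP^1$-bundle. It is the projectivization of a holomorphic bundle $\EE_p$ of rank two, namely the restriction of a universal bundle to $\{p\}\times M$ (see \cite[Section 9]{AB}). The unitary structure determines a hermitian metric on $\EE_p$ up to a conformal factor. Its Chern connection induces $D$ on $\fg_p$, which is the bundle of traceless endomorphisms of $\EE_p$. By \eqref{univ_curv} and the Bianchi identity, $u(\cdot,\cdot)(p)$ is a closed hermitian form with values in the hermitian part of $\fg_p$.

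\subsection{Extending vector bundles from curves}
The following proposition will allow us to prescribe $\VV$ near a curve.

\begin{proposition}\label{extension}
Let $M$ be a smooth projective threefold and $Y'\subset M$ a closed subscheme of dimension one. Let $\WW$ be a vector bundle of rank two on $Y'$ whose determinant extends to $M$. Then, after $\WW$ is twisted by a suitable line bundle from $M$, it is the restriction of a vector bundle $\VV$ of rank two on $M$.
\end{proposition}
\begin{proof}
After twisting, we may assume that $\WW$ is globally generated and that its determinant is the restriction of $L=L_1\otimes L_2$, with $L_1,L_2$ very ample on $M$. A general section of $\WW$ has no zeros, so $\WW$ is an extension of $L|_{Y'}$ by $\OO_{Y'}$. Let $\xi\in H^1(Y',L^{-1})$ be its class.\par

Consider sections $f_i\in H^0(M,L_i)$, $i=1,2$, whose common zero locus $\Gamma$ is a smooth curve disjoint from $Y'$. With a suitable choice of sign, the Koszul extension
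$$0\to\OO_M\to L_1\oplus L_2\to I_\Gamma\otimes L\to0$$
restricts on $Y'$ to the \v Cech class $[1/(f_1f_2)]$ for the affine cover $\{f_1\neq0\}$, $\{f_2\neq0\}$. This class is a regular function of $(f_1,f_2)$. We claim that its values on any non-empty Zariski-open set of pairs span $H^1(Y',L^{-1})$. Indeed, their span contains all Taylor coefficients of this function. The coefficient of $(t_1t_2)^k$ along $(f_1+t_1g_1,f_2+t_2g_2)$ is
$$\big[(g_1g_2)^k/(f_1f_2)^{k+1}\big].$$
For large $k$, the sections $(g_1g_2)^k$ span $H^0(Y',L^k)$, by Serre vanishing for the embedding of $Y'$ given by $|L_1|\times|L_2|$. Moreover, every \v Cech class can be written as $[h/(f_1f_2)^{k+1}]$ with $h\in H^0(Y',L^k)$ and $k$ large. This proves the claim.\par

Choosing general pairs one after the other, we can therefore write $\xi=\sum_jc_j\xi_j$, where $c_j\neq0$ and the $\xi_j$ come from Koszul extensions of pairwise disjoint curves $\Gamma_j$. Pull these extensions back to $\Ext^1(I_{\bigcup\Gamma_j}\otimes L,\OO_M)$, and let $\VV$ be the middle term of their linear combination with the coefficients $c_j$. The $j$-th summand is locally split away from $\Gamma_j$. Hence $\VV$ is locally isomorphic to $L_1\oplus L_2$ along the curves and to $\OO_M\oplus L$ elsewhere. It is thus locally free, and its restriction to $Y'$ is the extension with class $\xi$.
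\end{proof}

\section{Proof of Theorems \ref{mthm_euler} and \ref{mthm_bundle}}\label{proof_section}
From now on, $M$ is the moduli space with the Narasimhan-Seshadri metric $\omega$. We first describe the zeros of $H$ on $M$. We then reduce the positivity of $H$ on a projective bundle to the positivity of a quadratic form along these zeros, compute this form in a model case, and construct $\VV$.

\subsection{The zeros of the holomorphic sectional curvature}
We represent points of $\PP(TM)$ by unit vectors $v$. Let $Z\subset\PP(TM)$ be the zero set of $H$, and let $d$ be the distance from $Z$ in some fixed metric. By \eqref{itoh}, $Z$ is the zero set of $u$ or, equivalently, of $[v^*,v]$. For a tangent vector $n$ of $\PP(TM)$ at a point of $Z$, we write $\dot u(n)\in\cA^0$ for the derivative of $u$ in the direction $n$.\par

Let $[v]\in Z$ lie over the class of $\theta\in\cF$. In a flat trivialization, $v$ is antiholomorphic, so polarization gives $[v(y_1)^*,v(y_2)]=0$ for all $y_1,y_2$. Thus, locally,
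\begin{equation}\label{local_v}
v=e\,d\bar\varphi,
\end{equation}
where $\varphi$ is a non-constant holomorphic function and $e$ is a constant hermitian matrix with eigenvalues $\pm\frac12$. The matrix $e$ is determined up to sign, and it spans a parallel line subbundle $\ft\subset\fg$. Note that $\la e,e\ra=\frac12$ and that $\ad_e^2$ is the orthogonal projection onto $\ft^\perp$.\par

The flat bundle $\ft$ has holonomy in $\{\pm1\}$, and it is non-trivial because $\fg$ has no parallel sections. By Riemann-Roch, the harmonic $(0,1)$-forms with values in $\ft$ are exactly the multiples of $v$. Hence a second point $[v']\in Z$ over the same point of $M$ gives a different subbundle $\ft'$. We must then have
\begin{equation}\label{orth}
\ft\perp\ft',\qquad v\perp v',
\end{equation}
since otherwise $\la e,e'\ra[e,e']$ would be a non-zero global parallel section of $\fg$.\par

For $\zeta\in\CC$, the connection
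\begin{equation}\label{line}
\theta_\zeta=\theta+\zeta v-\bar\zeta v^*
\end{equation}
belongs to $\cF$, and $v$ is harmonic for it. Therefore, \eqref{line} is horizontal. It projects to a holomorphic curve in $M$ with parallel velocity $v$, whose tangent directions lie in $Z$. These curves are the Prym varieties of \cite{NR2}, but we will only need the following properties.

\begin{proposition}\label{zeros}
The set $Z$ is a finite disjoint union of embedded elliptic curves, each parametrized by \eqref{line}. For every non-zero normal vector $n$ of $Z$, we have $\dot u(n)\neq0$. For each component of $Z$, there is a point $q\in C$ such that $\fg_q$ has trivial holonomy along this component.
\end{proposition}
\begin{proof}
Consider a tangent vector of $TM$ at $v$ with horizontal part $a$ and vertical part $w$. The $\ft$-components of $a$ and $w$ are multiples of $v$, and they correspond to moving along \eqref{line} and to rescaling $v$. We may thus assume that $a$ and $w$ take their values in $\ft^\perp$. By \eqref{sff}, the variation of $v$ is $\dot v=w-\db u(v,a)$. It takes its values in $\ft^\perp$ and satisfies
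\begin{equation}\label{lin_harm}
\db^*\dot v=-m(v,a).
\end{equation}
Suppose that $\dot u=0$, i.e., $[v^*,\dot v]+[\dot v^*,v]=0$. Away from the zeros of $v$, we can write $\dot v=[v,s]$ with a unique section $s$ of $\ft^\perp$, and our assumption becomes $s^*=-s$. At a zero $y=0$ of order $k$, the section $\bar y^ks$ is smooth, and by taking adjoints, so is $y^ks$. The equation $\bar y^k(y^ks)=y^k(\bar y^ks)$ shows that the Taylor series of $y^ks$ is divisible by $y^k$. A smooth function with this property is $y^k$ times a smooth function, so $s$ is smooth on $C$. Now \eqref{lin_harm} reads $[v,\partial_ys+a^*]=0$. Hence $a^*=-\partial_ys$, i.e., $a=\db s$. Since $a$ is harmonic, we get $a=0$, $s=0$ and $w=0$.\par

It follows that, near each of its points, $Z$ coincides with the tangent lift of the curve \eqref{line} and that $\dot u$ is injective on normal vectors. Each component of the compact set $Z$ is thus a quotient of $\CC$ by a group of holomorphic isometries without fixed points, i.e., by a lattice.\par

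For a lattice vector $\lambda$, there is a gauge transformation which takes $\theta_\zeta$ to $\theta_{\zeta+\lambda}$ for all $\zeta$. Its value at $q$ gives the holonomy of $\fg_q$. It fixes $v$ and hence $e$. On the double cover $\tilde C$ where $e$ is single-valued, we have $v=e\bar\alpha$ for a holomorphic one-form $\alpha\neq0$. The gauge transformation acts on the eigenbundles of $\ad_e$ with eigenvalues $\pm1$ by $r_\lambda^{\pm1}$, where $r_\lambda:\tilde C\to U(1)$ satisfies $r_\lambda^{-1}dr_\lambda=\bar\lambda\alpha-\lambda\bar\alpha$. For a basis $\lambda_1,\lambda_2$ of the lattice, the map $(r_{\lambda_1},r_{\lambda_2})$ pulls back the area form of $U(1)^2$ to a non-zero constant multiple of $\sqrt{-1}\alpha\wedge\bar\alpha$. It has non-zero degree and is thus surjective. We let $q$ be the image in $C$ of a preimage of $(1,1)$.
\end{proof}

Let $\iota:Z\to M$ be the projection, which is a holomorphic immersion, and put $Y=\iota(Z)$. Due to \eqref{orth}, the curve $Y$ has finitely many singular points, and at each of them its branches are coordinate axes in suitable holomorphic coordinates. On each component of $Z$, we fix the parameter $\zeta$ with its parallel unit velocity $v$. We denote by $\cN^*\subset\iota^*T^*M$ the conormal bundle of $\iota$.

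\subsection{A criterion for positivity}
Let $\chi$ be a closed hermitian form with values in $\fh$ such that $\chi(v,\bar v)=0$ on $Z$. Let $\mu$ be a parallel section of $\iota^*\fh$ over a small open subset of $Z$, extended smoothly to $M$. We associate to these data the local section
$$\tau(w)=\la\chi(w,\bar v),\mu\ra$$
of $\cN^*$. Along $Z$, we have $|B|=|\nabla_{\bar v}\tau|$ by \eqref{def_B}.\par

We claim that $\re\la\Lambda\chi,\mu\ra$ vanishes on $Z$ and that its differential along $Z$ is determined by $\tau$. To see this, let $h=\la\chi(v,\bar v),\mu\ra$. The fields $S,\bar S$ are tangent to the preimage of $Z$ in the unit sphere bundle, and $\chi(v,\bar v)$, $S\mu$, $\bar S\mu$ vanish there. Therefore,
$$\la\Lambda\chi(v),\mu\ra=-\bar SSh+\la\chi(R(v,\bar v)v,\bar v),\mu\ra+O(d^2).$$
Since $R(v,\bar v)v$ vanishes on $Z$, the one-jet of the second summand is determined by $\tau$. The one-jet of $\bar SSh$ along $Z$ is determined by that of $h$. Finally, $h$ vanishes on $Z$, and because $\chi$ is closed, its derivative along a vector with horizontal part $a$ and vertical part $w$ is $2\re(\tau(w)+(\nabla_v\tau)(a))$. This proves the claim.\par

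We denote the differential in question by $\ell_\tau$. The argument shows that $\tau\mapsto\ell_\tau$ is a real linear differential operator on $Z$ which is independent of $\fh$, $\chi$ and $\mu$. For a normal vector $n$ of $Z$ and a real number $\varepsilon$, we set
\begin{equation}\label{def_Q}
Q_\tau(n,\varepsilon)=2\|\db\dot u(n)\|^2+\varepsilon\,\ell_\tau(n)+\varepsilon^2|\nabla_{\bar v}\tau|^2.
\end{equation}\par

Now, let $\VV$ be a hermitian holomorphic bundle of rank two on $M$. Let $\fh$ be its bundle of traceless hermitian endomorphisms, and let $\chi$ be the negative of the traceless part of its curvature. We identify a line in $\VV$ with the element $\mu\in\fh$ which has eigenvalue $\frac12$ on this line. In this way, $\pi:\PP(\VV)\to M$ becomes a sphere bundle in $\fh$. For a local non-vanishing holomorphic section $\xi$ of the tautological line bundle and the Gram matrix $\mathsf h$ of a local holomorphic frame of $\VV$, put
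$$\psi=\log|\xi|^2-\tfrac12\log\det\mathsf h.$$
The form $\sqrt{-1}\partial\db\psi$ is globally defined and positive on the fibers. Hence, for a smooth real function $\Phi$ on $\PP(\VV)$ and small $\varepsilon>0$, the form
$$\omega_\varepsilon=\pi^*\omega+\varepsilon\sqrt{-1}\partial\db\psi+\varepsilon^2\sqrt{-1}\partial\db\Phi$$
is K\"ahler.

\begin{proposition}\label{criterion}
Assume that $\chi(v,\bar v)=0$ on $Z$, so that $\iota^*\PP(\VV)$ is flat. Assume also that for every local parallel section $\mu(\zeta)$ of $\iota^*\PP(\VV)$, with associated section $\tau$ of $\cN^*$, the quadratic form
\begin{equation}\label{form}
(n,\varepsilon)\mapsto Q_\tau(n,\varepsilon)-\varepsilon^2\,\partial_\zeta^2\partial_{\bar\zeta}^2\Phi(\mu(\zeta))
\end{equation}
is positive definite at every point. Then $\omega_\varepsilon$ has positive holomorphic sectional curvature for all sufficiently small $\varepsilon>0$.
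\end{proposition}
\begin{proof}
Fix $\mu\in\PP(\VV)$ over $x\in M$. Choose a holomorphic frame $e_0,e_1$ near $x$ which is unitary at $x$, such that $e_0(x)$ spans the line $\mu$ and the Taylor series of $\mathsf h$ has no purely holomorphic or antiholomorphic terms of degree one or two. Given $v\in T_xM$ and $\eta\in\CC$, take a holomorphic disc $\gamma$ with
$$\gamma'(0)=v,\qquad \nabla_t\gamma'(0)=w:=-\varepsilon B(v,\mu),$$
and lift it to $c(t)=(\gamma(t),[e_0+\eta te_1])$. Every tangent vector at $\mu$ is of the form $c'(0)$. By \eqref{disc}, it suffices to prove that
$$T:=-\partial_t\partial_{\bar t}|c'|^2_{\omega_\varepsilon}=R(v)-|w|^2-\varepsilon\,\partial_t^2\partial_{\bar t}^2(\psi\circ c)-\varepsilon^2\partial_t^2\partial_{\bar t}^2(\Phi\circ c)$$
is positive at $t=0$ when $(v,\eta)\neq0$. All constants below are uniform, by compactness.\par

Along $\gamma$, and modulo $t^3$ and $\bar t^3$, the normalized Gram matrix has the Taylor series
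$$\hat{\mathsf h}:=\mathsf h/\sqrt{\det\mathsf h}=I+|t|^2\big(\Theta_0+t\Theta_1+\bar t\Theta_1^*+|t|^2\Theta_2\big).$$
The matrix of $\chi_\gamma:=\chi(\gamma',\bar\gamma')$ is $\partial_{\bar t}(\partial_t\hat{\mathsf h}\cdot\hat{\mathsf h}^{-1})$. Thus, at $t=0$,
$$\Theta_0=\chi_\gamma,\qquad 2\Theta_1=\nabla_t\chi_\gamma,\qquad 4\Theta_2=\nabla_{\bar t}\nabla_t\chi_\gamma+O(|\Theta_0|^2).$$
The coefficient of $|t|^4$ in $\psi\circ c$ is
$$(\Theta_2)_{00}+2\re\big(\eta(\Theta_1^*)_{10}\big)+|\eta|^2(\Theta_0)_{11}-\tfrac12\big(|\eta|^2+(\Theta_0)_{00}\big)^2.$$
It follows that
\begin{align}
-\partial_t^2\partial_{\bar t}^2(\psi\circ c)={}&-\re\la\nabla_{\bar t}\nabla_t\chi_\gamma,\mu\ra+2|\eta|^4\label{psi_exp}\\
&+O\big(|\Theta_1||\eta|+|\Theta_0||\eta|^2+|\Theta_0|^2\big).\nonumber
\end{align}
If $v=0$, we obtain $T=(2\varepsilon+O(\varepsilon^2))|\eta|^4>0$. We may therefore assume that $|v|=1$.\par

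Since $\chi(v,\bar v)$ and $S(\chi(v,\bar v))$ vanish on $Z$, we have $\Theta_0=O(d)$ and $\Theta_1=O(d+\varepsilon)$. The number $-\partial_t^2\partial_{\bar t}^2(\Phi\circ c)$ depends only on the two-jet of $c$. It equals $\Phi_4(v,\mu)+O(\varepsilon+|\eta|+|\eta|^4)$, where the smooth function $\Phi_4$ is its value for $\eta=0$ and $w=0$. Combining this with \eqref{variation} and \eqref{psi_exp}, we find
$$T=T_0+2\varepsilon|\eta|^4+O\big(\varepsilon^3+\varepsilon d^2+\varepsilon(d+\varepsilon)|\eta|+\varepsilon d|\eta|^2+\varepsilon^2|\eta|^4\big),$$
where
$$T_0=R(v)+\varepsilon\re\la\Lambda\chi(v),\mu\ra+\varepsilon^2\big(|B|^2+\Phi_4\big).$$
By Young's inequality, there is a constant $c_1$ such that, for small $\varepsilon$,
\begin{equation}\label{T_bound}
T\geq T_0-c_1\varepsilon(d+\varepsilon)^{4/3}\geq T_0-c_1\varepsilon^{1/3}(d+\varepsilon)^2.
\end{equation}\par

If $[v]\in Z$, then the disc with $\eta=0$ and $w=0$ has the same two-jet as the parallel section $\mu(\zeta)$. Hence $\Phi_4=-\partial_\zeta^2\partial_{\bar\zeta}^2\Phi(\mu(\zeta))$ there. By Taylor expansion in the directions normal to $Z$, the function $T_0$ agrees with \eqref{form} up to $O((d+\varepsilon)^3)$. Thus, $T_0\geq c_2(d+\varepsilon)^2$ for some $c_2>0$ as long as $d$ and $\varepsilon$ are small. When $d$ is bounded away from zero, so is $R(v)$, and such an inequality holds for small $\varepsilon$ as well. In view of \eqref{T_bound}, the proposition is proven.
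\end{proof}

\subsection{An identity for the Green operator}
For $p\in C$ and hermitian $\mu\in\fg_p$, let $[p,\mu]$ be the distributional section of $\fg$ given by $\la s,[p,\mu]\ra=\la s(p),\mu\ra$. Fix a coordinate $y$ centered at $p$, and let $\tilde\mu(y)$ be the local parallel extension of $\mu$. Near $p$, we have
\begin{equation}\label{log}
G[p,\mu]=-\tfrac1\pi\log|y|^2\,\tilde\mu(y)+(\text{a smooth section}).
\end{equation}
The smooth summand depends smoothly on the connection, as one sees by cutting off the logarithmic term and applying $G$ to the resulting smooth error. We let $\rho_p(\mu)$ be the real part of the product of its value at $p$ with $\mu$. This defines a smooth function on the hermitian part of the bundle $\fg_p$ over $M$.\par

Now, fix $p\neq q$ and a component of $Z$. Let $\mu$ and $\nu$ be local parallel hermitian sections of $\fg_p$ and $\fg_q$ along this component, so that they are constant along \eqref{line}. We write $\mu^\perp,\nu^\perp$ for their components in $\ft^\perp$, and we put
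\begin{gather*}
f=[p,\mu]+[q,\nu],\qquad \tau_f(w)=\la u(w,v),f\ra,\\
\rho_f=\rho_p(\mu)+2\re\la(G[q,\nu])(p),\mu\ra+\rho_q(\nu).
\end{gather*}
Note that $\tau_f$ is the section of $\cN^*$ associated to the closed hermitian form $(u(\cdot,\cdot)(p),u(\cdot,\cdot)(q))$ and to $(\mu,\nu)$.

\begin{proposition}\label{green}
With $k=GKGf$, we have
\begin{equation}\label{square}
Q_{\tau_f}(n,\varepsilon)+\tfrac12\varepsilon^2\,\partial_\zeta^2\partial_{\bar\zeta}^2\rho_f=2\big\|\db\big(\dot u(n)+\varepsilon k\big)\big\|^2.
\end{equation}
The section $\tau_f$ depends only on $\mu^\perp$ and $\nu^\perp$. Moreover, there is a constant $c_0>0$, uniform along the component, such that \eqref{square} is at least
$$c_0\big(|n|^2+\varepsilon^2|\mu^\perp|^2+\varepsilon^2|\nu^\perp|^2\big).$$
\end{proposition}
\begin{proof}
We first compute $\ell_{\tau_f}$. On all of $TM$, we have $S\Delta=A$ and $\bar S\Delta=A^*$, while $Sv=0$ and $\bar Sv=-\db u$ by \eqref{sff}. Differentiating $\Delta u=m(v,v)$ and using \eqref{star}, we obtain
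$$\Delta Su=-2Au,\qquad \Delta\bar Su=-2A^*u.$$
Since $\bar SA=N^*N-\db^*\ad_{\db u}$, a second differentiation gives
$$\Delta\bar SSu=2A^*GAu-2N^*Nu+4AGA^*u+2\db^*[\db u,u].$$
By \eqref{itoh}, we also have $u(R(v,\bar v)v,v)=2GN^*PNu$. Substituting into \eqref{def_Lambda} and using \eqref{star}, we arrive at $\Lambda u=4GKu+O(d^2)$. As $K$ is self-adjoint,
\begin{equation}\label{ell}
\ell_{\tau_f}(n)=4\re\la GK\dot u(n),f\ra=4\re\la\db\dot u(n),\db k\ra.
\end{equation}\par

Next, differentiating $\Delta u(w,v)=m(w,v)$ in the direction $\bar v$ yields in the same way
$$(\nabla_{\bar v}u)(w,v)=-2GA^*u(w,v)=-2GA^*GN^*w.$$
Therefore, $B=-2PNGAGf$, and
\begin{equation}\label{Bsq}
|\nabla_{\bar v}\tau_f|^2=4\|PNGAGf\|^2.
\end{equation}\par

Along \eqref{line}, the Laplacian is $\Delta+\zeta A+\bar\zeta A^*+|\zeta|^2N^*N$. Let $G_\zeta$ be its inverse. In the Neumann series of $G_\zeta$, the coefficient of $\zeta\bar\zeta$ is $-GKG$. The coefficient of $\zeta^2\bar\zeta^2$ consists of one term with two factors $N^*N$, six terms with the factors $N^*N,A,A^*$ in any order, and six terms with the factors $A,A,A^*,A^*$ in any order. They can be grouped as
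\begin{align*}
GKGKG&-GA^*G\,(N^*N-A^*GA)\,GAG\\
&-GAG\,(N^*N-AGA^*)\,GA^*G.
\end{align*}
Because $[v^*,v]=0$, the involution $s\mapsto s^*$ commutes with $N^*N$. It also commutes with $G$, exchanges $A$ and $A^*$, and fixes $f$. Hence the last two summands have the same pairing with $f$, and by \eqref{star},
\begin{equation}\label{rho4}
\tfrac14\la(\partial_\zeta^2\partial_{\bar\zeta}^2G_\zeta)f,f\ra=\|\db k\|^2-2\|PNGAGf\|^2.
\end{equation}
These operations are legitimate for our distribution $f$. Indeed, $f$ lies in the Sobolev space $H^{-2}$, each of the three summands maps $H^{-2}$ continuously to $H^4$, the operator $P$ is smoothing, and $k\in H^2$.\par

Normalize $\varphi(p)=0$ in \eqref{local_v}. The parallel extension of $\mu$ with respect to $\theta_\zeta$ is
\begin{equation}\label{par_ext}
\tilde\mu_\zeta=\exp\big((\bar\zeta\varphi-\zeta\bar\varphi)\ad_e\big)\mu.
\end{equation}
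All of its derivatives of positive order in $\zeta,\bar\zeta$ are $O(|y|)$. Thus, the corresponding derivatives of the logarithmic term in \eqref{log} tend to zero at $p$, and the same holds at $q$. The left-hand side of \eqref{rho4} is therefore $\frac14\partial_\zeta^2\partial_{\bar\zeta}^2\rho_f$. Now \eqref{square} follows from \eqref{def_Q}, \eqref{ell}, \eqref{Bsq} and \eqref{rho4}.\par

The operator $G$ preserves $\ft$, and $N,A,A^*$ annihilate the sections of $\ft$. Hence $k$ and $\tau_f(w)=\la w,NGf\ra$ depend only on $\mu^\perp$ and $\nu^\perp$. Since $k=-\partial_\zeta\partial_{\bar\zeta}(G_\zeta f)$, we infer from \eqref{log} and \eqref{par_ext} that near $p$
$$k=-\tfrac1\pi|\varphi|^2\log|y|^2\,\mu^\perp+(\text{a smooth section}),$$
and similarly near $q$. Thus, $k$ is smooth only if $\mu^\perp=0$ and $\nu^\perp=0$. On the other hand, $\dot u(n)$ is always smooth, and it is non-zero for $n\neq0$. Consequently, the linear map $(n,\mu^\perp,\nu^\perp)\mapsto\db(\dot u(n)+k)$ is injective. The lower bound follows from the compactness of the component.
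\end{proof}

\subsection{Proof of Theorem \ref{mthm_bundle}}\label{proof_bundle}
For each component of $Z$, we choose a point $q$ as in Proposition \ref{zeros} and a non-zero parallel hermitian section $\nu$ of $\ft_q^\perp$ along the entire component. The dependence of $q$ and $\nu$ on the component is suppressed in the notation. Fix $p\in C$ different from all the points $q$, and put $\EE=\EE_p$. We saw in the proof of Proposition \ref{zeros} that the holonomy along $Z$ fixes $e$. After a choice of sign on each component, $e$ is thus a global parallel section of $\iota^*\fg_p$. We write points of $\iota^*\PP(\EE)$ as
$$\mu=\mu_0e+\mu^\perp,\qquad \mu_0^2+2|\mu^\perp|^2=1.$$
By Proposition \ref{green}, the bundle $\EE$ and the function $-\frac12\rho_p$ satisfy the hypotheses of Proposition \ref{criterion} except at $\mu=\pm e$. To deal with these points, we add to the $e$-component of the curvature a small multiple of the global section
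$$\tau_0(w)=\la u(w,v)(q),\nu\ra$$
of $\cN^*$.\par

{\it The deformation of $\EE$ near $Y$.} On each component of $Z$, take a small disc whose image avoids the singular points of $Y$, and a smaller closed concentric disc. Let $\sigma_1$ solve $\nabla_{\bar v}\sigma_1=\tau_0$ in $\cN^*$ on the larger disc, and let $\sigma_2$ solve the same equation on the complement of the smaller disc. This complement is a Stein curve, so $\sigma_2$ exists and can be chosen to vanish over all singular points of $Y$. Let $\varrho$ be a cut-off function which is $1$ near the smaller disc and has compact support in the larger one. Then $\sigma=\varrho\sigma_1+(1-\varrho)\sigma_2$ is a smooth section of $\cN^*$ with
\begin{equation}\label{sigma}
\nabla_{\bar v}\sigma=\tau_0+(\partial_{\bar\zeta}\varrho)(\sigma_1-\sigma_2),
\end{equation}
and $\sigma_1-\sigma_2$ is holomorphic on the annulus.\par

Near the disc, choose coordinates on $M$ with $Y=\{z_2=z_3=0\}$ and a holomorphic trivialization of $\EE$. Let $b$ be the traceless holomorphic endomorphism of $\EE$, defined for $z_1$ in the annulus, which is linear in $z_2,z_3$ and satisfies $\partial b=2(\sigma_1-\sigma_2)\otimes e$ along $Y$. The forms $b\,\db\varrho(z_1)$, one for each component, extend by zero to a $(0,1)$-form $\beta$ on a small neighborhood $U$ of $Y$. It vanishes at all points of $Y$ and satisfies $\db\beta=0$ and $\beta\wedge\beta=0$.\par

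We also need a smooth hermitian section $s$ of $\fg_p$ with
\begin{equation}\label{s_cond}
s|_Y=0,\qquad \la\partial s,e\ra=\sigma\ \text{ along } Z.
\end{equation}
These conditions are compatible with partitions of unity, so it suffices to meet them near a given point of $Y$. Let the branches through this point be coordinate axes, and write $\sigma=\sum_{j\neq i}\sigma_{ij}(z_i)dz_j$ on the $i$-th branch. Let $e_i$ be the value of $e$ at the origin of that branch. Extend $e_i$ by parallel transport along each branch, and then smoothly to a neighborhood. By \eqref{orth}, the $e_i$ are mutually orthogonal along $Y$. If there is more than one branch, then all $\sigma_{ij}(0)$ vanish. It follows that
$$s=\sum_i4\re\Big(\sum_{j\neq i}\sigma_{ij}(z_i)z_j\Big)e_i$$
satisfies \eqref{s_cond}, where $i$ runs over the branches.\par

For small $\delta>0$, let $\WW_\delta$ be the smooth bundle $\EE|_U$ with the holomorphic structure $\db+\delta\beta$ and the metric $\la\exp(\delta s)\cdot,\cdot\ra$. Its determinant is $\det\EE|_U$. Along each branch of $Y$, it coincides with $\EE$ as a hermitian holomorphic bundle. In particular, the negative $\chi_\delta$ of its traceless curvature satisfies $\chi_\delta(v,\bar v)=0$ on $Z$, and $\iota^*\PP(\WW_\delta)=\iota^*\PP(\EE)$ as flat bundles. The first variation of the Chern connection is $\beta-\beta^*+\partial s$. Since $\beta$ vanishes on $Y$, we obtain along $Z$
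$$\chi_\delta(w,\bar v)=u(w,v)(p)+\delta\kappa(w)+O(\delta^2),\quad \kappa(w)=(\nabla_{\bar v}\partial s)(w)-(\nabla_w\beta)(\bar v).$$
By \eqref{sigma} and \eqref{s_cond}, we have $\la\kappa,e\ra=\tau_0$.\par

Let $\mu(\zeta)$ be a local parallel section of $\iota^*\PP(\EE)$, and note that $\mu_0$ and $|\mu^\perp|$ are constant along it. Put
$$f=[p,\mu]+[q,\delta\mu_0\nu],\qquad r=|\mu^\perp|+\delta.$$
The section $\tau$ associated to $\chi_\delta$ and $\mu$ then satisfies
\begin{equation}\label{tau_est}
\tau=\tau_f+\delta\la\kappa,\mu^\perp\ra+O(\delta^2)=\tau_f+O(\delta r),\qquad \tau_f=O(r).
\end{equation}
These estimates are uniform and hold with any fixed number of derivatives along $Z$.\par

{\it The choice of $\Phi$.} We can write $\rho_f=\rho_p(\mu)+\delta\rho_1+\delta^2\rho_2$, where $\rho_1,\rho_2$ are smooth functions on $\iota^*\PP(\EE)$ which do not depend on $\delta$. The function $\rho_p$ is defined on all of $\PP(\EE)$, whereas $\rho_1,\rho_2$ may disagree on different branches over a singular point of $Y$. However, due to \eqref{orth}, the immersion $\iota^*\PP(\EE)\to\PP(\EE)$ is injective on the compact set $\{\mu=\pm e\}$, so it embeds a neighborhood of this set. We can thus choose smooth functions $\rho_1',\rho_2'$ on $\PP(\EE)$ whose pull-backs agree with $\rho_1,\rho_2$ near $\{\mu=\pm e\}$. Let
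$$\Phi=-\tfrac12\big(\rho_p+\delta\rho_1'+\delta^2\rho_2'\big).$$
On $\iota^*\PP(\EE)$, the function $\Phi+\frac12\rho_f$ is $O(\delta)$ together with its derivatives, and it vanishes on a fixed neighborhood of $\{\mu^\perp=0\}$. Therefore,
\begin{equation}\label{Phi_est}
-\partial_\zeta^2\partial_{\bar\zeta}^2\Phi=\tfrac12\partial_\zeta^2\partial_{\bar\zeta}^2\rho_f+O(\delta|\mu^\perp|^2).
\end{equation}
By \eqref{tau_est} and \eqref{Phi_est}, the form \eqref{form} differs from the left-hand side of \eqref{square} by $O(\delta(|n|^2+\varepsilon^2r^2))$. According to Proposition \ref{green}, the latter is at least
$$c_0\big(|n|^2+\varepsilon^2|\mu^\perp|^2+\varepsilon^2\delta^2\mu_0^2|\nu|^2\big)\geq c_3\big(|n|^2+\varepsilon^2r^2\big),$$
with $c_3>0$ independent of $\delta\leq1$. Here we used $\mu_0^2+2|\mu^\perp|^2=1$. We can thus fix $\delta>0$ so small that \eqref{form} is positive definite everywhere.\par

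{\it The extension to $M$.} Let $Y'\subset U$ be the subscheme defined by $I_Y^3$. The restriction of $\WW_\delta$ to the projective scheme $Y'$ is algebraic, and its determinant extends to $M$. Twisting $\WW_\delta$ by a hermitian line bundle changes neither its projectivization nor $\chi_\delta$. After such a twist, Proposition \ref{extension} provides a holomorphic bundle $\VV$ on $M$ and an isomorphism $\VV|_{Y'}\cong\WW_\delta|_{Y'}$.\par

We lift this isomorphism locally to holomorphic maps and glue the lifts with a partition of unity. The result is a smooth isomorphism $\Psi:\VV\to\WW_\delta$ near $Y$ such that $\db\Psi$ vanishes to order three along $Y$. We use $\Psi$ to transport the metric and the function $\Phi$. After shrinking the neighborhood, we extend them to a metric on $\VV$ and a smooth function on $\PP(\VV)$. The Chern connections of $\VV$ and $\WW_\delta$, as well as their curvatures, agree at all points of $Y$. Since the hypotheses of Proposition \ref{criterion} only involve these data and the restriction of $\Phi$ to $\pi^{-1}(Y)$, they hold for $\VV$. Hence $\omega_\varepsilon$ has positive holomorphic sectional curvature for small $\varepsilon>0$, and Theorem \ref{mthm_bundle} is proven.

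\subsection{Proof of Theorem \ref{mthm_euler}}
Let $M$ and $\VV$ be as in Theorem \ref{mthm_bundle}, and let $h$ be the hyperplane class of $M$. The total Chern class of $M$ is
$$(1+h)^6(1+2h)^{-2}=1+2h+3h^2+0\cdot h^3,$$
so $M$ has Euler characteristic zero. The same is then true for the fiber bundle
$$X=\PP(\VV)\times\PP^{n-4}$$
over $M$. Projection from a line contained in $M$ is a birational map to $\PP^3$, so the projective manifold $X$ is rational. We equip $X$ with the product of the metric from Theorem \ref{mthm_bundle} and the Fubini-Study metric. For a non-zero tangent vector $(v_1,v_2)$, we have $R(v_1,v_2)=R(v_1)+R(v_2)>0$, where the left-hand side is the quartic curvature form of $X$. This completes the proof.

\end{document}
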